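\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{notation}[thm]{Notation}
\newtheorem{convention}[thm]{Convention}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BPn}[1]{\BP\langle #1\rangle}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\fS}{\mathbf{S}}
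\newcommand{\fB}{\mathbf{B}}
\newcommand{\fBP}{\mathbf{BP}}
\newcommand{\fQ}{\mathbf{Q}}
\newcommand{\fV}{\mathbf{V}}
\newcommand{\fZ}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\fil}{\operatorname{fil}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tSym}{\overline{\operatorname{Sym}}{}}

\title[A finite resolution of $\TC(\BPn{n})$]{A finite resolution of the algebraic K-theory\\ of truncated Brown--Peterson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

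\begin{document}

\begin{abstract}
We show that, at every prime and every height, the $p$-complete topological cyclic homology of any $\bE_1$ $\MU$-algebra form of $\BPn{n}$ is built from $2^{n+2}+2^n(n+1)(p-1)$ suspensions of $\BPn{n+1}_p^\wedge$. This lifts Angelini-Knoll's computation of mod $(p,v_1,\dots,v_n)$ syntomic cohomology to a statement about the spectrum itself. In particular, the conclusion of the Hahn--Wilson conjecture holds for $\K(\BPn{n}_p^\wedge)_p^\wedge$. We also prove the prediction of Ausoni and Rognes for the mod $(p,v_1,\dots,v_n)$ homotopy of $\TC(\BPn{n})$ at all heights: at every odd prime where the Smith--Toda complex $V(n)$ exists and, by constructing the quotient directly, at every prime $p\ge n+3$. Along the way, we show that $\BPn{n}_2^\wedge$ is determined by its cohomology for all $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
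By work of B\"okstedt--Madsen~\cite{BM94} and Rognes~\cite{Rog99}, the $p$-complete algebraic K-theory of $\Z_p$ is assembled from finitely many suspensions of the $p$-complete Adams summand of topological K-theory. In other words, algebraic K-theory carries $\BPn{0}_p^\wedge$ to a spectrum built from $\BPn{1}_p^\wedge$. Ausoni and Rognes~\cite{AR02} found the same pattern in the mod $(p,v_1)$ homotopy of $\TC(\BPn{1})$. They predicted that in general the mod $(p,v_1,\dots,v_n)$ homotopy of $\TC(\BPn{n})$ is a free $\F[v_{n+1}]$-module of rank $2^{n+2}+2^n(n+1)(p-1)$, as it would be for a sum of that many suspensions of $\BPn{n+1}$.

Hahn and Wilson~\cite{HW22} proved for $\bE_3$ $\MU$-algebra forms that $\TC(\BPn{n})_p^\wedge$ has fp-type $n+1$ in the sense of Mahowald--Rezk~\cite{MR99}. This example led them to conjecture that every spectrum of fp-type $m$ lies in the thick subcategory generated by $\BPn{m}_p^\wedge$, see~\cite[Conjecture~1.1]{LP24}. The conjecture holds for $m=1$ by Lee--Pstr\k{a}gowski~\cite{LP24}, but a recent preprint gives counterexamples for $m=2$~\cite{OAI26a}. Neither work decides it for the motivating example when $n\ge 1$.

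The most precise information available at all heights is due to Angelini-Knoll~\cite{AK26}. He showed that the mod $(p,v_1,\dots,v_n)$ syntomic cohomology of every $\bE_1$ $\MU$-algebra form of $\BPn{n}$ is free over $\F[v_{n+1}]$ on the set $\cB$ of monomials
\[
\lambda_T,\qquad \partial\lambda_T,\qquad \lambda_T\Xi_{j,d}\quad (1\le j\le n+1,\ j\notin T,\ 0<d<p).
\]
Here $T\subset\{1,\dots,n+1\}$ and $\lambda_T=\prod_{i\in T}\lambda_i$. The classes $\partial$, $\lambda_i$ and $\Xi_{j,d}$ have Adams weight $1$ and degrees
\[
|\partial|=-1,\qquad |\lambda_i|=2p^i-1,\qquad |\Xi_{j,d}|=2(p-d)p^{j-1}-1 .
\]
Let $\cB^s\subset\cB$ consist of the monomials of Adams weight $s$. We prove that each of these generators is the bottom class of an actual copy of $\BPn{n+1}_p^\wedge$.

\begin{thmx}[Theorems~\ref{thm:TC} and~\ref{thm:K}]\label{A}
Let $p$ be any prime, let $n\ge 0$, and let $R$ be any $\bE_1$ $\MU$-algebra form of $\BPn{n}$. There are maps of spectra
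\[
0=X_{n+3}\to X_{n+2}\to\dots\to X_0=\TC(R)_p^\wedge
\qquad\text{with}\qquad
X_s/X_{s+1}\simeq\bigoplus_{x\in\cB^s}\Sigma^{|x|}\BPn{n+1}_p^\wedge ,
\]
and this tower lifts to the motivic filtration. Thus $\TC(R)_p^\wedge$ is built from $2^{n+2}+2^n(n+1)(p-1)$ suspensions of $\BPn{n+1}_p^\wedge$. The spectrum $\K(R_p^\wedge)_p^\wedge$ is built from $2^{n+1}-2$ more.
\end{thmx}

We say that an object is \emph{built from} a list of objects if it has a finite filtration with these quotients. No retracts are allowed.

\begin{remark}
For example, $\TC(\mathrm{ku})_2^\wedge$ is built from twelve suspensions of $\BPn{2}_2^\wedge$, with layers in degrees $\{0\}$, $\{-1,1,3,3,7\}$, $\{2,6,6,8,10\}$ and $\{9\}$. To our knowledge, even membership in the thick subcategory generated by $\BPn{n+1}_p^\wedge$ is new for every $n\ge 1$. The telescope and Lichtenbaum--Quillen properties studied in~\cite[Theorem~A]{AK26} hold throughout that thick subcategory. They do not characterize it, since the counterexamples of~\cite{OAI26a} are fp-spectra that satisfy the telescope conjecture.
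\end{remark}

We deduce Theorem~\ref{A} from Angelini-Knoll's computation and the following general criterion. Let $\fS$ be the $p$-complete evenly filtered sphere. The mild condition of finite type is explained in Definition~\ref{def:ft}.

\begin{thmx}[Theorem~\ref{thm:recognition}]\label{B}
Let $m\ge 1$ and let $X$ be an $\fS$-module of finite type. Then $X$ is built from finitely many shifts of $\tau_{\ge 2*}\BPn{m}_p^\wedge$ if and only if $\pi_*(\gr^*X/(p,v_1,\dots,v_m))$ is finite. If this group is finite and lies in weights $0\le w<p^{m+1}-1$, then one shift for each element of a basis suffices.
\end{thmx}

We next turn to the prediction of Ausoni and Rognes. A Smith--Toda complex $V(n)$ is a finite $p$-local spectrum with $\BP_*V(n)\cong\BP_*/(p,v_1,\dots,v_n)$.

\begin{thmx}[Theorems~\ref{thm:AR} and~\ref{thm:VK}]\label{C}
Let $p$ be odd and let $n$ and $R$ be as in Theorem~\ref{A}.
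\begin{enumerate}
\item If $V(n)$ exists, then the motivic spectral sequence collapses and
\[
V(n)_*\TC(R)\cong\F[v_{n+1}]\{\cB\}
\]
as modules over $\F[v_{n+1}^k]$, for any $v_{n+1}^k$-self-map of $V(n)$. There is an exact sequence
\[
0\to\Sigma^{-2}M_n\to V(n)_*\K(R_p^\wedge)\to V(n)_*\TC(R)\to\F\{\partial\}\to 0,
\]
where $M_n$ is the augmentation ideal of the exterior algebra on classes $\overline\tau_1,\dots,\overline\tau_n$ with $|\overline\tau_i|=2p^i-1$.
\item If $p\ge n+3$, then, whether or not $V(n)$ exists, the operators $p,v_1,\dots,v_{n+1}$ on syntomic cohomology lift to successive self-maps of $\TC(R)_p^\wedge$ and its iterated cofibers, and
\[
\pi_*\bigl(\TC(R)/(p,v_1,\dots,v_n)\bigr)\cong\F[v_{n+1}]\{\cB\}
\]
as $\F[v_{n+1}]$-modules. This quotient is equivalent to $V(n)\otimes\TC(R)$ when $V(n)$ exists.
\end{enumerate}
\end{thmx}

\begin{remark}
Part~(1) was known in low heights: see~\cite{BM94} for $n=0$, \cite{AR02,HRW22} for $n=1$, \cite{AKACHR25,AK26} for $n=2$, and~\cite{AK26} for $n=3$. The collapse for $n>3$ is left open in~\cite{AK26}. It turns out to follow from a count of base $p$ digits. According to recent preprints, $V(n)$ exists for every $n$ at some prime~\cite{OAI26b}, and $V(4)$ exists for all $p\ge 11$~\cite{Ang26}. Part~(2) depends on Theorem~\ref{A}. It includes cases, such as $n=7$ and $p=11$, in which $V(n)$ is known not to exist~\cite{Nav98}.
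\end{remark}

\begin{remark}
The proof of Theorem~\ref{B} starts from a vanishing range for odd degree operations on $\BPn{m}$. At odd primes such a range is due to Angeltveit--Lind~\cite{AL17}, with a corrected proof by Lee~\cite[Theorem~1.3]{Lee24}. At $p=2$, Lee proves it for $m\le 2$ and conjectures it in general. We give a different argument, using vector bundles on punctured affine space, that works at all primes. It also shows that $\BPn{m}_2^\wedge$ is determined by its cohomology (Corollary~\ref{cor:unique}), which is left open for $m\ge 4$ in~\cite[Remark~1.4]{Lee24}.
\end{remark}

\begin{remark}
The number of copies used for $\TC(R)_p^\wedge$ in Theorem~\ref{A} is the least possible for the motivic filtration. It is also the least possible for the spectrum whenever $V(n)$ exists, see Remark~\ref{rem:minimal}. We do not determine the attaching maps, and we do not remove the hypothesis that $R$ is an $\MU$-algebra.
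\end{remark}

\section{Local cohomology}\label{sec:local}
We state the vanishing theorem in Section~\ref{sec:koszul}, study the relevant vector bundles in Section~\ref{sec:bundles}, and complete the proof in Section~\ref{sec:vanishing}.

\begin{convention}
We fix a prime $p$ and an integer $m\ge 1$, and set $D=p^{m+1}-1$. Algebraic objects are graded by \emph{weight}, which is half of the usual internal degree. We write $N(w)$ for the shift with $N(w)_u=N_{u-w}$. All maps preserve weight.
\end{convention}

\subsection{A Koszul complex}\label{sec:koszul}
Consider the polynomial rings
\[
S=\F[x_0,\dots,x_m],\qquad P=\F[t_1,t_2,\dots],\qquad G=\F[q_0,q_1,\dots],
\]
in which $x_i$, $t_i$ and $q_i$ have weight $p^i-1$. They have a second grading, by \emph{length}, in which $x_i$ and $q_i$ have length $1$ and $t_i$ has length $0$. Over $S$ and $G$ we form $\Hom$ and $\Ext$ separately for each shift in length, and a vanishing statement refers to all such shifts. Put $t_0=1$ and make $M=S\otimes P$ into a $G$-algebra by
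\begin{equation}\label{eq:f}
q_k\longmapsto f_k=\sum_{i=0}^{\min(k,m)}x_i\,t_{k-i}^{p^i}.
\end{equation}
Let $\overline G=G/(q_k:k>m)$ and $\fm=(x_0,\dots,x_m)$. Since $f_0,\dots,f_m$ arise from $x_0,\dots,x_m$ by a unitriangular substitution over $P$, we have
\begin{equation}\label{eq:triangular}
M=P[f_0,\dots,f_m]\qquad\text{and}\qquad (f_0,\dots,f_m)M=\fm M .
\end{equation}
Let $C$ be the Koszul complex of $M$ on $f_{m+1},f_{m+2},\dots$, placed in cohomological degrees $\le 0$.

\begin{thm}\label{thm:vanishing}
If $s\ge 1$ and $w<D$, then $\Ext_G^s(M,\overline G(w))=0$ and $H^s\Hom_S(C,S(w))=0$.
\end{thm}

\subsection{Vector bundles}\label{sec:bundles}
Let $U=\operatorname{Spec}S\smallsetminus\{\fm\}$, with structure sheaf $\cO$. Sheaves on $U$ are graded by weight, that is, they are $\mathbb G_m$-equivariant. Recall that $H^0(U,\cO)=S$ and $H^j(U,\cO)=0$ for $0<j<m$. Set
\[
\delta=\sum_{i=0}^m(p^i-1),\qquad c=D-\delta=p^{m+1}-(p^m+\dots+p)+m-1 ,
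\]
so that $0<c\le p^{m+1}-p^m$. For a locally free sheaf $\cL$, let $\tSym\,\cL=\bigoplus_d\tSym^d\cL$ be the quotient of $\Sym\cL$ by the $p$-th powers of the local sections of $\cL$.

\begin{notation}
For $r\ge 1$, let $\cF_r$ be the free $\cO$-module on symbols $y_{r,b}$ of weight $p^r-p^b$, for $0\le b<r$. Let $\cG_r$ be the free $\cO$-module on symbols $z_{r,a}$ of weight $p^r-p^a$, for $0\le a<r-m$. Define
\[
\phi_r\colon\cG_r\to\cF_r,\qquad z_{r,a}\longmapsto\sum_{i=0}^m x_i^{p^a}y_{r,a+i}.
\]
At each point of $U$ the matrix of $\phi_r$ is in echelon form and has full rank. Hence $\cG_r$ is a subbundle of $\cF_r$, and $\cL_r=\cF_r/\cG_r$ is a vector bundle. Note that $\cL_r=\cF_r$ for $r\le m$.
\end{notation}

\begin{lem}\label{lem:pbw}
The restriction of $C$ to $U$ is a resolution of $\cA=\cO[t_1,t_2,\dots]/(f_k:k>m)$. The algebra $\cA$ has an exhaustive increasing filtration with associated graded $\tSym(\bigoplus_{r\ge 1}\cL_r)$, in which $y_{r,b}$ is represented by $t_{r-b}^{p^b}$.
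\end{lem}
\begin{proof}
At a point of $U$, let $i$ be least with $x_i\ne 0$. There $f_k$ is a unit multiple of $t_{k-i}^{p^i}$ plus a polynomial in the $t_j$ with $j<k-i$. So $f_{m+1},\dots,f_K$ is a regular sequence on every fiber of $\mathbb A^K_U\to U$. By the local criterion for flatness~\cite[Corollary to Theorem~22.5]{Mat86}, its Koszul complex on $\mathbb A^K_U$ is exact in negative degrees. The first claim follows by letting $K$ tend to infinity.

Let $\cL=\bigoplus_r\cL_r$. The Frobenius-semilinear map $y_{r,b}\mapsto y_{r+1,b+1}$ carries $\phi_r(z_{r,a})$ to $\phi_{r+1}(z_{r+1,a+1})$, so it induces an operation $y\mapsto y^{[p]}$ on $\cL$. The substitution $y_{r,b}\mapsto t_{r-b}^{p^b}$ carries $\phi_r(z_{r,a})$ to $f_{r-a}^{p^a}$. It therefore identifies $\Sym\cL/(y^p-y^{[p]})$ with $\cA$. Thus $\cA$ is the restricted enveloping algebra of the abelian restricted Lie algebra $\cL$, and we filter it by polynomial degree in $\cL$. The stalks of $\cL$ are free. By the Poincar\'e--Birkhoff--Witt theorem, the monomials with exponents less than $p$ in a basis of a stalk of $\cL$ form a basis of the stalk of $\cA$. This proves the second claim.
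\end{proof}

\begin{defin}
A vector bundle $\cL$ on $U$ is \emph{positive} if there is a finite exact sequence $0\to\cL\to\cE^0\to\dots\to\cE^k\to 0$ in which each $\cE^j$ is free on finitely many generators of weight at least $c$.
\end{defin}

\begin{lem}\label{lem:BR}
The bundle $\cL_r$ is positive for $r>m$.
\end{lem}
\begin{proof}
We use the dual of the Buchsbaum--Rim complex~\cite[\S A2.6]{Eis95}. Let $g=r-m$ and
\[
\cE^j={\textstyle\bigwedge^{g+1+j}}\cF_r\otimes\Sym^j(\cG_r^\vee)\otimes\det\cG_r^\vee,\qquad 0\le j\le m-1,
\]
with differential given by multiplication by $\phi_r\in\cF_r\otimes\cG_r^\vee$. Locally $\cF_r\cong\cG_r\oplus\cL_r$, and the Koszul complex $\bigwedge\cG_r\otimes\Sym\cG_r^\vee$ has cohomology $\det\cG_r$. Hence $\cE^\bullet$ is a resolution of $\cL_r$.

A generator of $\cE^j$ is specified by a subset $J\subset\{0,\dots,r-1\}$ of size $g+1+j$ and by indices $0\le a_1,\dots,a_j<g$. Its weight is
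\[
\sum_{b\in J}(p^r-p^b)-\sum_{l=1}^j(p^r-p^{a_l})-\sum_{a=0}^{g-1}(p^r-p^a)
=\Bigl(p^r-\sum_{b=g}^{r-1}p^b\Bigr)+\sum_{b\notin J}p^b+\sum_{l=1}^jp^{a_l}.
\]
The bracket equals $p^g(p^m-p^{m-1}-\dots-1)$, which is at least $p^{m+1}-(p^m+\dots+p)$ because $g\ge 1$. The last two sums have $m-1$ terms between them, each at least $1$. So the weight is at least $c$.
\end{proof}

\begin{lem}\label{lem:DP}
If $\cL$ is positive, $d\ge 1$ and $j<m$, then $H^j(U,\tSym^d\cL)$ vanishes in weights less than $c$.
\end{lem}
\begin{proof}
We derive the functor $\tSym^d$ in the manner of Dold--Puppe~\cite{DP61}. Let $\widetilde\cE^\bullet$ be the cosimplicial sheaf corresponding to $\cE^\bullet$ under the Dold--Kan correspondence. Its terms are finite sums of the $\cE^j$. On an affine open subset of $U$, the map $\cL\to\cE^\bullet$ is a quasi-isomorphism of bounded complexes of projectives, hence a homotopy equivalence. So $\cL\to\widetilde\cE^\bullet$ is locally a cosimplicial homotopy equivalence, and this property is preserved by applying any functor levelwise. It follows that $\tSym^d\widetilde\cE^\bullet$ is a right resolution of $\tSym^d\cL$ by free sheaves on generators of weight at least $dc$. In total degree $j<m$, the hypercohomology spectral sequence involves only the global sections of these free sheaves, and those lie in weights at least $dc\ge c$.
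\end{proof}

\subsection{The vanishing range}\label{sec:vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
We first show that
\begin{equation}\label{eq:local}
H^j_\fm(C)\text{ vanishes in weights less than $c$ for all $j\le m$.}
\end{equation}
Let $P_0\subset P$ be spanned by the monomials that are not divisible by any $t_{r-b}^{p^b}$ with $r>m$ and $0\le b<r$. Let $C'=C/(S\otimes P_0)$. The local cohomology of the free module $S\otimes P_0$ lies in degree $m+1$, so $H^j_\fm(C)\to H^j_\fm(C')$ is injective for $j\le m$. The complex $C'$ is zero in weights less than $p^{m+1}-p^m$, and in particular in weights less than $c$. In those weights we therefore have $H^j_\fm(C')\cong H^{j-1}(U,C')$.

In Lemma~\ref{lem:pbw}, the sheaf $\cO\otimes P_0$ accounts exactly for the factor $\tSym(\bigoplus_{r\le m}\cL_r)$. So $C'|_U$ is quasi-isomorphic to a sheaf with an exhaustive increasing filtration whose associated graded is
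\[
P_0\otimes\bigoplus_{d\ge 1}\tSym^d\Bigl(\bigoplus_{r>m}\cL_r\Bigr).
\]
Finite sums of positive bundles are positive, and cohomology on $U$ commutes with filtered colimits. Thus~\eqref{eq:local} follows from Lemmas~\ref{lem:BR} and~\ref{lem:DP}.

Now $C$ is a complex of free $S$-modules, and the socle of $H^{m+1}_\fm(S)$ has weight $-\delta$. By local duality, $H^s\Hom_S(C,S(w))$ is dual, length by length, to the weight $w-\delta$ part of $H_\fm^{m+1-s}(C)$. This vanishes for $s\ge 1$ and $w<D$ by~\eqref{eq:local}.

Finally, identify $\overline G$ with the subring $\F[q_0,\dots,q_m]$ of $G$. By~\eqref{eq:triangular}, $C$ is a complex of free $\overline G$-modules representing $M\otimes_G^{\mathbb L}\overline G$. Hence $\Ext^s_G(M,\overline G(w))=H^s\Hom_{\overline G}(C,\overline G(w))$. Again by~\eqref{eq:triangular}, the local cohomology of $C$ at $(q_0,\dots,q_m)$ is $H^*_\fm(C)$. So local duality over $\overline G$ gives the same vanishing.
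\end{proof}

\begin{cor}\label{cor:unique}
Let $p=2$ and let $Y$ be a bounded below $2$-local spectrum of finite type. If $H^*(Y;\mathbb F_2)\cong H^*(\BPn{m};\mathbb F_2)$ as modules over the Steenrod algebra, then $Y_2^\wedge\simeq\BPn{m}_2^\wedge$.
\end{cor}
\begin{proof}
As explained in~\cite[\S1.3]{Lee24}, it suffices to show that the Adams $E_2$-page for maps $Y_2^\wedge\to\BPn{m}_2^\wedge$ vanishes in stem $-1$. The complex that computes this page in~\cite[Lemma~2.4, Construction~3.6]{Lee24} is the $S$-linear dual of $C$, and $H^s\Hom_S(C,S(w))$ contributes to stem $-2w-s$. Stem $-1$ requires $s\ge 1$ and $w\le 0$, so Theorem~\ref{thm:vanishing} applies.
\end{proof}

\section{Comodules}\label{sec:comodules}
In this section, we transfer Theorem~\ref{thm:vanishing} to a class of $\BP_*\BP$-comodules. The main step is to find a filtration whose associated graded is a sum of copies of $M$.

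\begin{rec}\label{rec:BP}
Let $(\Lambda,\Gamma)=(\Z_p\otimes\BP_*,\Z_p\otimes\BP_*\BP)$, with Araki generators $v_i$ and $v_0=p$. Put
\[
I_i=(v_0,\dots,v_{i-1}),\qquad I=I_{m+1},\qquad \fn=(v_0,v_1,\dots),\qquad A=\Lambda/(v_k:k>m).
\]
We write $t_i\in\Gamma$ for the conjugates of the usual generators. The monomials $t^\alpha$ form a basis of $\Gamma$ as a right $\Lambda$-module. The right unit formula~\cite[A2.2.5]{Rav86} gives
\begin{equation}\label{eq:units}
\eta_L(v_k)\equiv\eta_R(v_k)\bmod I_k\Gamma,\qquad
\eta_L(v_k)\equiv\sum_{i=0}^kt_{k-i}^{p^i}\,\eta_R(v_i)\bmod\fn^2\Gamma .
\end{equation}
We write the coaction on a left comodule as $\psi(x)=\sum_\alpha t^\alpha\otimes r_\alpha(x)$, so that $r_0$ is the identity.
\end{rec}

\begin{defin}
A comodule $N$ is \emph{regular} if it is concentrated in weights $\ge 0$, each $N_u$ is finitely generated over $\Z_p$, the sequence $v_0,\dots,v_m$ is regular on $N$, and $\Ext^s_\Gamma(\Lambda(u),N/IN)=0$ for all $s\ge 1$ and all $u$. We write $\overline N$ for the graded vector space of primitives in $N/IN$.
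\end{defin}

Set $e=p^m$. What matters about this number is that $p^m-1<e<p^{m+1}-1$. Filter $\Lambda$ multiplicatively by placing every $v_k$, including $v_0$, in filtration $e$. The associated graded is $G$, with filtration equal to $e$ times length.

\begin{lem}\label{lem:filtration}
A regular comodule $N$ has a separated filtration $N=F^0\supset F^1\supset\cdots$ with $\fn F^\nu\subset F^{\nu+e}$ such that $\gr_FN\cong M\otimes\overline N$ as $G$-modules. Here $\overline N_u$ lies in filtration $u$, and each $y\in\overline N_u$ lifts to a primitive of $N$ that represents $1\otimes y$.
\end{lem}
\begin{proof}
\emph{An auxiliary filtration.} For $0\le i\le m$, assign to $v_i$ the \emph{order} $e-(p^i-1)$. These orders are positive and strictly decreasing in $i$. Let $J_a$ be the ideal generated by the monomials in $v_0,\dots,v_m$ of order at least $a$. By the first congruence in~\eqref{eq:units}, $J_a$ is invariant, and each monomial $v^E$ of order $a$ is invariant modulo $J_{a+1}$. By regularity, $N$ is free over the subring $\Z_p[v_1,\dots,v_m]$. Hence there is an isomorphism of comodules
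\begin{equation}\label{eq:J}
J_aN/J_{a+1}N\cong\bigoplus_{v^E\text{ of order }a}v^E\cdot N/IN .
\end{equation}
Define $\Lambda$-submodules $W^\nu=\bigoplus_u(J_{\nu-u}N)_u$. Then $W^0=N$ and the filtration $W$ is separated. Multiplication by $v_i$ raises this filtration by $e$ if $i\le m$, and by at least $p^i-1>e$ if $i>m$. By~\eqref{eq:J} we have $\gr_WN=S\otimes N/IN$, where $x_i$ is the class of $v_i$ and $(N/IN)_u$ lies in filtration $u$.

\emph{The filtration $F$.} Let $F^\nu$ be the set of $x$ such that $r_\alpha(x)\in W^\nu$ for all $\alpha$. It is the kernel of the comodule map $N\to\Gamma\otimes_\Lambda N/W^\nu$, so it is a subcomodule of $N$, and it is contained in $W^\nu$. The coaction induces an injection
\begin{equation}\label{eq:leading}
\gr_FN\longrightarrow P\otimes\gr_WN=M\otimes N/IN .
\end{equation}
Since $\psi(v_kx)=\eta_L(v_k)\psi(x)$, the second congruence in~\eqref{eq:units} shows that $v_kF^\nu\subset F^{\nu+e}$. It also shows that~\eqref{eq:leading} carries multiplication by $v_k$ to multiplication by the element $f_k$ of~\eqref{eq:f}. It remains to show that the image is $M\otimes\overline N$.

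Let $x\in F^\nu$ be homogeneous, let $y=r_\alpha(x)$ have weight $u$, and put $a=\nu-u$. Then $y\in F^\nu$, so $y\in J_aN$. For $\beta\ne 0$, the element $r_\beta(y)\in W^\nu$ has weight less than $u$, so it lies in $J_{a+1}N$. Thus $y$ is primitive in~\eqref{eq:J}, and its class in $\gr_WN$ lies in $S\otimes\overline N$. So the image of~\eqref{eq:leading} is contained in $M\otimes\overline N$.

For the converse, descending induction on $i$ gives $\Ext_\Gamma^s(\Lambda(u),N/I_iN)=0$ for $s\ge 1$ and $i\le m+1$. Indeed, $v_i$ acts surjectively on these groups, which vanish for $u<0$ and are finitely generated over $\Z_p$. Hence every $y\in\overline N_u$ lifts to a primitive $\widetilde y\in N_u$. The comodule $\Gamma$ is the union of its subcomodules generated in weights $\le k$, and the successive quotients are sums of copies of $\Lambda(k)$. So the vanishing of $\Ext^1$ lets us extend $\widetilde y$ to a comodule map $h\colon\Gamma(u)\to N$. By the counit identity,
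\[
\psi(h(t^\alpha))=t^\alpha\otimes\widetilde y+(\text{terms whose right factor has weight greater than }u).
\]
Therefore $h(t^\alpha)\in F^u$, and its image under~\eqref{eq:leading} is $t^\alpha\otimes y$. By~\eqref{eq:triangular}, these elements generate $M\otimes\overline N$ over $G$.
\end{proof}

\begin{prop}\label{prop:comodule}
Let $N$ be a regular comodule and let $w<D$. Then $\Ext^s_\Lambda(N,A(w))=0$ for $s\ge 1$. Moreover, every linear form $\overline N_w\to\F$ is induced, by reduction modulo $I$, by a $\Lambda$-linear map $N\to A(w)$.
\end{prop}
\begin{proof}
By~\eqref{eq:triangular}, $M\otimes_G^{\mathbb L}\F$ is the complex $C/\fm C$, whose differential is zero. So $\operatorname{Tor}^G_s(M,\F)$ is concentrated in length $s$ and is finite in each weight. Consider a minimal free resolution of $\gr_FN=M\otimes\overline N$. Its $s$-th term has finitely many generators in each weight, and a generator of weight $u$ has filtration at most $se+u$.

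Lift generators one stage at a time, giving each kernel the induced filtration. In each weight the free modules involved are finitely generated over $\Z_p$ and complete for their filtrations. We therefore obtain a filtered free resolution $L_\bullet\to N$ whose associated graded is the minimal resolution.

Give $A$ the quotient filtration, so that $\gr A=\overline G$. Filter $E^\bullet=\Hom_\Lambda(L_\bullet,A(w))$ by letting $F^\nu E^s$ consist of the maps that raise filtration by at least $\nu$. This filtration is complete, because $E^s$ is a product of groups $A_u$. It is also exhaustive. To see this, note that $A_u$ lies in filtration at least $u$, since $v_1,\dots,v_m$ have weight less than $e$. A generator of $L_s$ of weight $u$ is sent into $A_{u-w}$, so $E^s=F^{-se-w}E^s$.

Each complex $\gr^\nu E^\bullet$ computes a product of groups $\Ext^*_G(M,\overline G(w-u))$ with $u\ge 0$. By Theorem~\ref{thm:vanishing}, it is exact in positive degrees. By completeness, so is every $F^\nu E^\bullet$, and hence so is $E^\bullet$. This proves the first claim, and it shows that $H^0(F^\nu E^\bullet)\to H^0(\gr^\nu E^\bullet)$ is surjective.

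Let $\varepsilon\colon M\to\overline G$ be the $G$-algebra map with $\varepsilon(x_i)=q_i$ and $\varepsilon(t_j)=0$ for $j\ge 1$. Given a linear form $\ell$ on $\overline N_w$, we can therefore lift $\varepsilon\otimes\ell\colon M\otimes\overline N\to\overline G(w)$ to a map $N\to A(w)$. By the last sentence of Lemma~\ref{lem:filtration}, the lift induces $\ell$.
\end{proof}

\section{Filtered spectra}\label{sec:filtered}
We recall the even filtration in Section~\ref{sec:even} and prove Theorem~\ref{B} in Section~\ref{sec:resolutions}.

\subsection{The even filtration}\label{sec:even}
For a decreasingly filtered spectrum $X$, we write $|X|$ for its colimit and $X/\tau^k$ for the filtered spectrum $X^*/X^{*+k}$. For a filtered or graded spectrum we set $X(w)=\Sigma^{2w}X^{*-w}$. For a graded spectrum $Z$ we set
\[
H^{s,w}(Z)=\pi_{2w-s}Z^w ,
\]
and we call $2w-s$ the degree, $w$ the weight and $s$ the Adams weight.

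\begin{rec}\label{rec:even}
The following facts are standard, see~\cite{GIKR22,GWX21,HRW22}. Apply the lax symmetric monoidal functor $E\mapsto\bigl(\operatorname{Tot}\tau_{\ge 2*}(\MU^{\otimes\bullet+1}\otimes E)\bigr)_p^\wedge$ to the sphere, to $\BP$, and to the $\BP$-module $\BPn{m}=\BP/(v_k:k>m)$. We obtain a commutative algebra $\fS$ in filtered spectra, an $\fS$-algebra $\fBP=\tau_{\ge 2*}\BP_p^\wedge$, and a $\fBP$-module $\fB=\tau_{\ge 2*}\BPn{m}_p^\wedge$. Write $\one=\gr\fS$. Tensor products of modules are taken over $\fS$ or $\one$.
\begin{enumerate}
\item We have $H^{s,w}(\one)=\Ext^s_\Gamma(\Lambda(w),\Lambda)$. This group vanishes unless $0\le s\le w$ and $p-1$ divides $w$. In particular, $\fS^w$ is $\max(w,0)$-connective.
\item The comodule algebras $\Lambda/I_i$ correspond to commutative $\one$-algebras $\one/I_i$, and $\one/I_{i+1}$ is the cofiber of $v_i\colon(\one/I_i)(p^i-1)\to\one/I_i$. We write $Z/I_i=Z\otimes\one/I_i$.
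\item The module $\gr\fBP$ has an exhaustive increasing filtration that starts with $\one$ and whose $k$-th quotient is a finite sum of copies of $\one(k)$. For a $\one$-module $Z$ that is bounded below in weight, $H^{*,*}(\gr\fBP\otimes Z)$ is a $\Gamma$-comodule, and there is a convergent Adams spectral sequence from its $\Ext$ groups to $H^{*,*}(Z)$.
\item If $X$ and $X'$ are $\fS$-modules and $k\ge 1$, then the obstruction to lifting a map $X\to X'/\tau^k$ to $X'/\tau^{k+1}$ lies in the group $[\gr X,\Sigma^{2k+1}\gr X'(-k)]$ of $\one$-module maps.
\end{enumerate}
\end{rec}

\begin{defin}\label{def:ft}
An $\fS$-module $X$ has \emph{finite type} if each $\pi_*\gr^wX$ is a finitely generated $\Z_p$-module, $\gr^wX=0$ for $w\ll 0$, and there is an integer $b$ such that $X^w$ is $(w-b)$-connective for all $w$. We write
\[
\Hb^{s,w}(X)=H^{s,w}(\gr X/I).
\]
\end{defin}

Modules of finite type are complete, and they are closed under shifts and cofibers. Note that $\Hb^{*,*}(\fB)=\F$, concentrated in bidegree $(0,0)$.

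We say that a $\one$-module $Z$ is \emph{$I$-complete} if, for each $0\le i\le m$, the inverse limit of the iterates of $v_i$ on $Z/I_i$ is zero. This condition is closed under limits. It holds if $Z$ is bounded below in weight and each $Z^w$ is $p$-complete, so it holds for $\gr X$ when $X$ has finite type.

\begin{lem}\label{lem:nakayama}
Let $Z$ be $I$-complete. Suppose that $H^{*,w}(Z/I)$ is finite for each $w$, and that $H^{s,w}(Z/I)$ vanishes unless $w\ge w_0$ and $s$ lies in a given interval. Then, for $0\le i\le m$, each $H^{*,w}(Z/I_i)$ is finitely generated over $\Z_p$, and $H^{s,w}(Z/I_i)$ vanishes in the same range. In particular, an $\fS$-module of finite type with $\Hb^{*,*}=0$ is zero.
\end{lem}
\begin{proof}
We use descending induction on $i$. For $i\ge 1$, the map $v_i$ on $Z/I_i$ is an equivalence in weights less than $w_0$, so $Z/I_i$ vanishes in these weights by completeness. The remaining claims then follow by induction on the weight from the cofiber sequence for $v_i$. For $i=0$, note that $Z^w$ is a $p$-complete complex of $\Z_p$-modules with finite mod $p$ cohomology. It is therefore equivalent to a finite complex of free modules with one generator for each basis element of that cohomology.
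\end{proof}

\subsection{Finite resolutions}\label{sec:resolutions}

\begin{defin}
An $\fS$-module $Y$ is \emph{regular} if it has finite type and $\Hb^{s,w}(Y)=0$ unless $s=0$ and $w\ge 0$.
\end{defin}

\begin{prop}\label{prop:maps}
Let $Y$ be regular and let $w<D$. Then $[\gr Y,\Sigma^s\gr\fB(w)]=0$ for $s\ge 1$, and every linear form on $\Hb^{0,w}(Y)$ is induced by a map of $\fS$-modules $Y\to\fB(w)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:nakayama}, $\gr Y/I_i$ is concentrated in Adams weight $0$ and in weights $\ge 0$ for all $i\le m+1$. By Recollection~\ref{rec:even}(3), so is $\gr\fBP\otimes\gr Y/I_i$. Hence $v_0,\dots,v_m$ is a regular sequence on the comodule $N=H^{0,*}(\gr\fBP\otimes\gr Y)$, and the Adams spectral sequence gives
\[
\Hb^{s,u}(Y)=\Ext^s_\Gamma(\Lambda(u),N/IN).
\]
So $N$ is a regular comodule with $\overline N=\Hb^{0,*}(Y)$. The universal coefficient spectral sequence for $\gr\fBP$-modules degenerates, because all modules involved lie in Adams weight $0$. It gives
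\[
[\gr Y,\Sigma^s\gr\fB(w)]=\Ext^s_\Lambda(N,A(w)).
\]
Proposition~\ref{prop:comodule} now proves the first claim and realizes any linear form by a map $Y\to\fB(w)/\tau$. The obstructions to lifting this map to $\fB(w)=\lim_k\fB(w)/\tau^k$ lie in the groups $[\gr Y,\Sigma^{2k+1}\gr\fB(w-k)]$, which vanish by the first claim.
\end{proof}

The next lemma constructs a weight decomposition in the sense of Bondarko~\cite{Bon10}.

\begin{lem}\label{lem:embed}
Let $X$ have finite type, with $\Hb^{s,w}(X)=0$ unless $s\ge 0$ and $w\ge 0$. Then there is a map $X\to Y$ to a regular module that is injective on $\Hb^{0,*}$.
\end{lem}
\begin{proof}
Choose $b$ as in Definition~\ref{def:ft}. For $k=-b,-b+1,\dots$ in turn, and for all $w\ge 0$ with $2w>k$, kill $\pi_k$ of the $w$-th term of the module constructed so far, by taking the cofiber of a map from a sum of modules $\Sigma^{k-2w}\fS(w)$. These modules are levelwise $k$-connective. So this step does not change lower homotopy groups, and it is surjective on $\pi_k$ at every level. Only weights $w\le k+b$ occur, so the connectivity bound $b$ is preserved. The groups to be killed are finitely generated, so finitely many cells are needed in each weight. Hence the colimit $Y$ has finite type, and $\gr^wY=0$ for $w<0$ by Lemma~\ref{lem:nakayama}.

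By construction $Y^w$ is $2w$-connective for $w\ge 0$. Therefore $H^{s,*}(\gr Y)=0$ for $s>0$, and it follows that $\Hb^{s,*}(Y)=0$ for $s>0$. On the other hand, the cells of $Y/X$ have the form $\Sigma^{-j}\fS(w)$ with $j=2w-k-1\ge 0$. Since $\Hb^{s,*}(\fS)=0$ for $s<0$, we get $\Hb^{s,*}(Y/X)=0$ for $s<0$. The long exact sequence shows that $\Hb^{s,*}(Y)=0$ for $s<0$ and that $\Hb^{0,*}(X)\to\Hb^{0,*}(Y)$ is injective.
\end{proof}

\begin{thm}\label{thm:recognition}
Let $X$ be an $\fS$-module of finite type.
\begin{enumerate}
\item The module $X$ is built from finitely many modules $\Sigma^{-s}\fB(w)$ if and only if $\Hb^{*,*}(X)$ is finite.
\item Suppose that $\Hb^{*,*}(X)$ is finite and lies in weights $0\le w<D$ and Adams weights $a\le s\le a'$. Then there are maps $0=X_{a'+1}\to\dots\to X_a=X$ with
\[
X_s/X_{s+1}\simeq\bigoplus_w\Sigma^{-s}\fB(w)^{\oplus\dim\Hb^{s,w}(X)} .
\]
\end{enumerate}
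\end{thm}
\begin{proof}
We begin with~(2). After suspending we may assume that $a=0$. Choose $X\to Y$ as in Lemma~\ref{lem:embed} and choose a homogeneous basis of $\Hb^{0,*}(X)$. Extend the elements of the dual basis to linear forms on $\Hb^{0,*}(Y)$ and realize them by Proposition~\ref{prop:maps}. We obtain a map from $X$ to a finite sum of modules $\fB(w)$ that is an isomorphism on $\Hb^{0,*}$. Its fiber $X_1$ has $\Hb^{0,*}(X_1)=0$ and $\Hb^{s,*}(X_1)=\Hb^{s,*}(X)$ for $s\ne 0$. Repeating the construction gives the tower, and $X_{a'+1}=0$ by Lemma~\ref{lem:nakayama}.

In~(1), finiteness is clearly necessary. For the converse, first let $Y$ be any regular module. Set $Y_{(0)}=Y$, and suppose that $Y_{(k)}$ has been constructed so that $Y_{(k)}(-k)$ is regular. Proposition~\ref{prop:maps} gives a map from $Y_{(k)}$ to a finite sum of copies of $\fB(k)$ that is an isomorphism on $\Hb^{0,k}$. Let $Y_{(k+1)}$ be its fiber. Then $Y/Y_{(k)}$ is built from finitely many shifts of $\fB$, and $\Hb^{*,*}(Y/Y_{(k)})$ is the part of $\Hb^{*,*}(Y)$ in weights less than $k$.

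Now suppose that $\Hb^{*,*}(X)$ is finite. After shifting, it lies in weights $\ge 0$ and in Adams weights $0\le s\le a'$, and we induct on $a'$. If $a'=0$, then $X$ is regular and $X_{(k)}=0$ for large $k$, so we are done. Otherwise, choose $X\to Y$ as in Lemma~\ref{lem:embed}. For large $k$, the composite $X\to Y/Y_{(k)}$ is still injective on $\Hb^{0,*}$. Its cofiber has finite $\Hb^{*,*}$, lying in Adams weights $0\le s\le a'-1$. By induction the cofiber is built from finitely many shifts of $\fB$, and hence so is $X$.
\end{proof}

\section{Syntomic cohomology}\label{sec:syntomic}
We resolve topological cyclic homology in Section~\ref{sec:TC}. We then construct its quotients in Section~\ref{sec:quotients} and compute their homotopy groups in Section~\ref{sec:collapse}.

\subsection{The motivic filtration}\label{sec:TC}

\begin{rec}\label{rec:mot}
Let $R$ be a connective $\bE_1$ $\MU$-algebra such that $\THH(R/\MU^{\otimes q+1})_p^\wedge$ is even for all $q\ge 0$. Following Hahn--Raksit--Wilson~\cite{HRW22}, see also~\cite[\S4]{AK26}, one sets
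\[
\fil^*_{\mathrm{mot}}F(R)_p^\wedge=\operatorname{Tot}\tau_{\ge 2*}F(R/\MU^{\otimes\bullet+1})_p^\wedge\qquad\text{for }F\in\{\TC^-,\TP\}.
\]
The fiber of $\varphi-\mathrm{can}$ is a complete $\fS$-module $\fil^*_{\mathrm{mot}}\TC(R)_p^\wedge$ with colimit $\TC(R)_p^\wedge$. The homotopy groups of its associated graded are the ($\MU$-based) \emph{syntomic cohomology} of $R$.
\end{rec}

\begin{prop}\label{prop:general}
Let $R$ be as in Recollection~\ref{rec:mot}, and suppose that its mod $(p,v_1,\dots,v_m)$ syntomic cohomology is finite. Then $X=\fil^*_{\mathrm{mot}}\TC(R)_p^\wedge$ has finite type, and $\TC(R)_p^\wedge$ is built from finitely many suspensions of $\BPn{m}_p^\wedge$.
\end{prop}
\begin{proof}
For $F\in\{\TC^-,\TP\}$, the graded $\MU_*$-module $\pi_{2*}F(R/\MU^{\otimes q+1})_p^\wedge$ is complete for the filtration coming from its collapsing homotopy fixed point or Tate spectral sequence. The quotients by the stages of this filtration are $p$-complete, and they are bounded below in weight because $R$ is connective. So $\gr X$ is an iterated limit of $I$-complete modules, and it is $I$-complete.

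By Lemma~\ref{lem:nakayama}, $\gr^wX$ has finitely generated homotopy, vanishes for $w\ll 0$, and is $(2w-a)$-connective for some constant $a$. Since $X$ is complete, it has finite type. The last claim follows from Theorem~\ref{thm:recognition}(1) by passing to colimits.
\end{proof}

\begin{remark}
By~\cite[Theorem~E]{AKHW24}, this applies to connective Morava K-theory $k(n)$ with $m=n+1$. So $\TC(k(n))_p^\wedge$ is also built from finitely many suspensions of $\BPn{n+1}_p^\wedge$.
\end{remark}

\begin{convention}
From now on $n\ge 0$, $m=n+1$, and $R$ is an \emph{$\bE_1$ $\MU$-algebra form of $\BPn{n}$}. This means that $R$ is a $p$-local $\bE_1$ $\MU$-algebra for which the unit induces an isomorphism $\Z_{(p)}[v_1,\dots,v_n]\to\pi_*R$. We write $X=\fil^*_{\mathrm{mot}}\TC(R)_p^\wedge$. Note that $I_m=(p,v_1,\dots,v_n)$.
\end{convention}

The following result is our only computational input.

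\begin{thm}[{Angelini-Knoll~\cite[\S2.4 and Theorem~B]{AK26}}]\label{thm:AK}
The ring $R$ satisfies the hypotheses of Recollection~\ref{rec:mot}, and $H^{*,*}(\gr X/I_m)$ is a free $\F[v_m]$-module on the set $\cB$ described in the introduction.
\end{thm}

\begin{thm}\label{thm:TC}
There are maps of $\fS$-modules $0=X_{n+3}\to\dots\to X_0=X$ with
\[
X_s/X_{s+1}\simeq\bigoplus_{x\in\cB^s}\Sigma^{-s}\fB(w_x),
\]
where the weight $w_x=(|x|+s)/2$ satisfies $0\le w_x<D$. The colimit of $\Sigma^{-s}\fB(w_x)$ is $\Sigma^{|x|}\BPn{n+1}_p^\wedge$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:AK}, $\cB$ is a basis of $\Hb^{*,*}(X)$. So $X$ has finite type by Proposition~\ref{prop:general}. The classes $\partial$, $\lambda_i$ and $\Xi_{j,d}$ have weights $0$, $p^i$ and $(p-d)p^{j-1}$. Hence
\[
0\le w_x\le p+p^2+\dots+p^m=\frac{p^{m+1}-p}{p-1}<D
\]
for every $x\in\cB$, and Theorem~\ref{thm:recognition}(2) applies.
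\end{proof}

\subsection{Quotients without Smith--Toda complexes}\label{sec:quotients}
We now combine Theorem~\ref{thm:TC} with sparseness. The method is modeled on algebraicity theorems at large primes, such as~\cite{Pst21}. The finite resolution takes the place of a bound on cohomological dimension.

Let $\iota$ be left Kan extension of filtered spectra along multiplication by $p-1$ on $\Z$. It is symmetric monoidal and is given by $(\iota Y)^w=Y^{\lceil w/(p-1)\rceil}$. By Recollection~\ref{rec:even}(1), $\fS\simeq\iota\fS'$, where $\fS'=\fS^{(p-1)*}$. The algebras $\one/I_i$ are concentrated in weights divisible by $p-1$, so we may regard them as algebras over $\fS'/\tau$. Applying $\iota$ gives commutative $\fS$-algebras $\fQ_i$ with
\[
\fQ_0=\fS/\tau^{p-1},\qquad \fQ_{i+1}=\operatorname{cofib}\bigl(v_i\colon\fQ_i(p^i-1)\to\fQ_i\bigr).
\]
Base change along $\fQ_0\to\fS/\tau$ recovers $\one/I_i$ and its self-map $v_i$.

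\begin{defin}
A \emph{reduction of $X$ modulo $I_i$} is an $\fS$-module $Z$ of finite type together with an equivalence of $\fQ_0$-modules $\fQ_0\otimes Z\simeq\fQ_i\otimes X$. In particular, $\gr Z\simeq\gr X/I_i$.
\end{defin}

\begin{remark}\label{rem:V}
The module $X$ is its own reduction modulo $I_0=0$. Suppose that $V(n)$ exists, and let $\fV$ be its image under the functor of Recollection~\ref{rec:even}. Then $\gr\fV\simeq\one/I_m$. So $\fV^w$ is $w$-connective, $\fV$ is obtained by applying $\iota$ to an $\fS'$-module, and $\fQ_0\otimes\fV\simeq\fQ_m$. Hence $\fV\otimes X$ is a reduction of $X$ modulo $I_m$, with colimit $V(n)\otimes\TC(R)$. Its spectral sequence is the motivic spectral sequence.
\end{remark}

\begin{prop}\label{prop:selfmap}
Let $p\ge n+3$ and $0\le i\le m$. Every reduction $Z$ of $X$ modulo $I_i$ admits a map $Z(p^i-1)\to Z$ that induces $v_i$ on $\gr Z$ and whose cofiber is a reduction modulo $I_{i+1}$. Any two reductions modulo $I_i$ are equivalent as $\fS$-modules.
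\end{prop}
\begin{proof}
Let $Z$ and $Z'$ be reductions modulo $I_i$ and let $u\ge 0$. We claim that every $\fQ_0$-module map $\fQ_0\otimes Z(u)\to\fQ_0\otimes Z'$ is induced by a map $Z(u)\to Z'$. By Recollection~\ref{rec:even}(4), it suffices to show that
\[
[(\gr X/I_i)(u),\ \Sigma^{2k+1}(\gr X/I_i)(-k)]=0\qquad\text{for }k\ge p-1 .
\]
By Theorem~\ref{thm:TC}, $\gr X/I_i$ is built from modules $\Sigma^{-s}\gr\fB(w)$ with $-i\le s\le m+1$ and
\[
0\le w\le\sum_{j=1}^mp^j+\sum_{j<i}(p^j-1)\le 2\,\frac{p^{m+1}-p}{p-1}<D .
\]
Here we used that $p\ge 3$. It is therefore enough to consider the groups
\[
[\gr\fB,\ \Sigma^{2k+1+s-s'}\gr\fB(w'-w-u-k)]
\]
for two such pairs $(s,w)$ and $(s',w')$. Since $p\ge m+2$, we have
\[
2k+1+s-s'\ge 2p-1-(2m+1)\ge 1 .
\]
We also have $w'-w-u-k<D$. So these groups vanish by Proposition~\ref{prop:maps} with $Y=\fB$, and the claim follows.

Applying the claim to $v_i\otimes X$ gives the self-map, and $\fQ_0$ tensored with its cofiber is $\fQ_{i+1}\otimes X$. Applying it to the identity of $\fQ_i\otimes X$ gives a map $Z\to Z'$ of complete modules that is an equivalence on associated gradeds.
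\end{proof}

\subsection{The motivic spectral sequence}\label{sec:collapse}
The following lemma holds at all primes and heights.

\begin{lem}\label{lem:digits}
Let $k\ge 1$. If $H^{s,w}(\gr X/I_m)$ and $H^{s',w+k}(\gr X/I_m)$ are both nonzero, then $s'\le s+k+1$.
\end{lem}
\begin{proof}
Since $v_m$ has weight $p^m-1$ and Adams weight $0$, we consider the weights of the elements of $\cB$ modulo $p^m-1$. Write integers $0\le\rho\le p^m-1$ with $m$ digits in base $p$, index the places by $\Z/m$, and let $\sigma(\rho)$ be the number of nonzero digits. We claim that the weight of each $x\in\cB^s$ is congruent to such a $\rho$ with
\[
\sigma(\rho)\le s\le\sigma(\rho)+1 .
\]
For $\lambda_T$ and $\partial\lambda_T$, take the number with digit $1$ in the places belonging to $T$ and digit $0$ elsewhere. For $\lambda_T\Xi_{j,d}$, add $p-d$ to this number in place $j-1$. If $j-1\notin T$, the result has $|T|+1$ nonzero digits. If $j-1\in T$ and $d>1$, it has $|T|$. If $j-1\in T$ and $d=1$, then place $j-1$ becomes $0$ and we carry $1$, cyclically, to place $j$. That place was empty because $j\notin T$, so again there are $|T|$ nonzero digits. This proves the claim.

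Choose such representatives $\rho$ and $\rho'$ for the two bidegrees in the statement. Then $\rho'=\rho+k-l(p^m-1)$ for an integer $l$, and $l\ge 0$ because $k\ge 1$. So $\rho'$ is reached from $\rho$ by $k$ steps that add $1$ and $l$ steps that replace $p^m-1$ by $0$. A step of the first kind increases $\sigma$ by at most one, and a step of the second kind decreases it. Thus
\[
s'\le\sigma(\rho')+1\le\sigma(\rho)+k+1\le s+k+1 .\qedhere
\]
\end{proof}

\begin{thm}\label{thm:AR}
Let $Z$ be a reduction of $X$ modulo $I_m$. Such a reduction exists if $V(n)$ exists or if $p\ge n+3$. The spectral sequence
\[
\F[v_{n+1}]\{\cB\}=H^{*,*}(\gr Z)\Longrightarrow\pi_*|Z|
\]
collapses. If $p$ is odd, then $\pi_*|Z|\cong\F[v_{n+1}]\{\cB\}$. For any self-map $v$ of $Z$ that induces $v_{n+1}^k$ on $\gr Z$, this isomorphism can be chosen to carry $v$ to $v_{n+1}^k$.
\end{thm}
\begin{proof}
Existence follows from Remark~\ref{rem:V} and Proposition~\ref{prop:selfmap}. Since $Z$ has finite type, the spectral sequence converges, with a finite filtration in each degree. A differential raises the weight by some $j\ge 1$ and raises the Adams weight by $2j+1>j+1$. So all differentials vanish by Lemma~\ref{lem:digits}.

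Now let $p$ be odd. Since $p=0$ in the algebra $\fQ_m$, the map $p\colon Z\to Z$ becomes null in $Z/\tau^{p-1}$. It therefore factors through $Z^{*+p-1}\to Z^*$. If $z\in\pi_*|Z|$ and $pz\ne 0$, then the classes detecting $z$ and $pz$ differ in weight by some $j\ge p-1\ge 2$. They have the same degree, so they differ in Adams weight by $2j>j+1$. This contradicts Lemma~\ref{lem:digits}. Hence $\pi_*|Z|$ is an $\F$-vector space. Its associated graded is free over $\F[v]$ on the classes $v_{n+1}^ix$ with $0\le i<k$ and $x\in\cB$, so any lifts of these classes form an $\F[v]$-basis.
\end{proof}

Together with Proposition~\ref{prop:selfmap}, this proves the assertions about $\TC$ in Theorem~\ref{C}.

\begin{remark}\label{rem:minimal}
Since $\Hb^{*,*}(\fB)=\F$, the module $X$ cannot be built from fewer than $|\cB|$ shifts of $\fB$. Suppose that $V(n)$ exists and that the spectrum $\TC(R)_p^\wedge$ is built from $r$ suspensions of $\BPn{n+1}_p^\wedge$. Since $V(n)_*\BPn{n+1}=\F[v_{n+1}]$, the total length of the groups $V(n)_i\TC(R)$ with $i\le K$ is at most $rK/|v_{n+1}|$ plus a constant. The collapse in Theorem~\ref{thm:AR} then forces $r\ge|\cB|$.
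\end{remark}

\section{Algebraic K-theory}\label{sec:K}
We conclude by passing from topological cyclic homology to the algebraic K-theory of the $p$-complete ring $R_p^\wedge$. Since $\pi_0R_p^\wedge=\Z_p$, the theorems of Dundas--Goodwillie--McCarthy~\cite{DGM13} and Hesselholt--Madsen~\cite{HM97} give a cofiber sequence
\begin{equation}\label{eq:trace}
\K(R_p^\wedge)_p^\wedge\longrightarrow\TC(R)_p^\wedge\longrightarrow\Sigma^{-1}H\Z_p ,
\end{equation}
which identifies the first term with the connective cover of the second.

By Theorem~\ref{thm:TC}, $X^w$ is connective for $w\ge 1$ and equals $\TC(R)_p^\wedge$ for $w\le 0$. Since $\fS$ is levelwise connective, levelwise truncation lifts~\eqref{eq:trace} to a cofiber sequence of $\fS$-modules of finite type
\[
X'\longrightarrow X\overset{\omega}{\longrightarrow}\Sigma^{-1}\fZ,\qquad\text{where }\fZ=\tau_{\ge 2*}H\Z_p .
\]
For $i\ge 1$, the class $v_i$ acts trivially on $H^{*,*}(\gr\fZ/I_i)$ for weight reasons. So $H^{*,*}(\Sigma^{-1}\gr\fZ/I_{i+1})$ has a basis of classes $\epsilon_T$ indexed by the subsets $T\subset\{1,\dots,i\}$, where $\epsilon_T$ has Adams weight $1-|T|$ and weight $\sum_{j\in T}(p^j-1)$.

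\begin{thm}\label{thm:K}
At every prime, $\K(R_p^\wedge)_p^\wedge$ is built from the spectra $\Sigma^k\BPn{n+1}_p^\wedge$, where $k$ runs through the degrees $|x|$ for $x\in\cB\smallsetminus\{\partial\}$ and the degrees $|\lambda_T|-2$ for nonempty $T\subset\{1,\dots,n+1\}$.
\end{thm}
\begin{proof}
The map $\omega$ is an isomorphism on $\pi_{-1}\gr^0$, so on $\Hb^{*,*}$ it sends $\partial$ to a unit multiple of $\epsilon_\emptyset$. No other element of $\cB$ shares a bidegree with any $\epsilon_T$. Hence $\Hb^{*,*}(X')$ has a basis consisting of $\cB\smallsetminus\{\partial\}$ and the desuspensions of the $\epsilon_T$ with $T\ne\emptyset$. The latter have degrees $|\lambda_T|-2$. All of these classes lie in weights $0\le w<D$, so Theorem~\ref{thm:recognition}(2) applies to $X'$.
\end{proof}

\begin{thm}\label{thm:VK}
If $V(n)$ exists, then there is an exact sequence
\[
0\to\Sigma^{-2}M_n\to V(n)_*\K(R_p^\wedge)\to V(n)_*\TC(R)\to\F\{\partial\}\to 0 .
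\]
\end{thm}
\begin{proof}
Additively, $V(n)_*H\Z_p$ is the exterior algebra on $\overline\tau_1,\dots,\overline\tau_n$. By~\eqref{eq:trace}, it suffices to show that $\omega_*\colon V(n)_*\TC(R)\to V(n)_*\Sigma^{-1}H\Z_p$ is zero in degrees other than $-1$. Suppose that $z$ has degree other than $-1$ and $\omega_*z\ne 0$. Then $\omega_*z$ is detected in the bidegree of some $\epsilon_T$ with $\emptyset\ne T\subset\{1,\dots,n\}$. The filtered map $\fV\otimes\omega$ cannot lower Adams weight, so $z$ is detected in Adams weight at most $1-|T|$. This forces $T=\{i\}$ for some $i$, and $z$ is detected by a multiple of a power of $v_{n+1}$. But the degree $2p^i-2$ of $\epsilon_{\{i\}}$ is not divisible by $2p^{n+1}-2$ when $1\le i\le n$, a contradiction.
\end{proof}

\end{document}
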